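# Uniqueness of Ricci flow under an optimal condition at infinity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a complete Ricci flow is the only complete Ricci flow with its initial metric, provided its curvature and injectivity radius satisfy an integral condition of Täcklind type. The curvature may grow quadratically, the metric may collapse at infinity, and the competing flows need no curvature bound. The condition is optimal among flows that attain their initial data in the sense of Topping. As an application, we obtain strong uniqueness for classes of initial metrics that are collapsed or have unbounded curvature.

## Introduction

The Ricci flow $\partial_t g=-2\operatorname{Ric}$ on a noncompact manifold shares a difficulty with the heat equation: a solution may be influenced from infinity. For the heat equation on $\mathbb R^n$, Täcklind [Tä] found the exact threshold. If $b$ is nondecreasing, solutions bounded by $e^{|x|b(|x|)}$ are determined by their initial data precisely when $\int^\infty ds/b(s)=\infty$.

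For the Ricci flow, most uniqueness theorems constrain *both* solutions. Chen and Zhu [CZ] assume bounded curvature. Kotschwar [Ko] allows quadratic growth under further hypotheses, and Lee [Lee] assumes $|\mathrm{Rm}|\le\alpha/t$. Chen [Ch] raised the problem of *strong uniqueness*, in which the second solution is only required to be complete. He solved it for three-manifolds of bounded nonnegative curvature. The case of surfaces was completed by Topping [To2].

Recently Huang and Peng [HP1, HP2] extended Perelman's pseudolocality theorem to all complete flows, and answered Chen's question for $\mathbb R^n$ in every dimension. Combined with [Ch, CZ], their theorem gives strong uniqueness when the initial metric has bounded curvature and positive injectivity radius. See also [HP3] for the Kähler and Hermitian settings.

A direct application of pseudolocality needs the initial metric to be almost Euclidean at one fixed scale. If that scale tends to zero at infinity, so does the time for which one gets an estimate. In this paper we determine how fast the geometry may degenerate without losing uniqueness.

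### The uniqueness theorem

All manifolds are connected, without boundary and of dimension $n\ge2$. Ricci flows are smooth up to any endpoint included in their time interval, and a flow is *complete* if each of its metrics is.

We allow a wide class of competitors, following Topping [To1]. A complete Ricci flow $\hat g(t)$, $t\in(0,T]$, on a manifold $\hat M$ is *issued from* $(M,g_0)$ if $M$ is an open subset of $\hat M$ and $\hat g(t)|_M\to g_0$ in $C^\infty_{\rm loc}$ as $t\to0$. The case $\hat M=M$ is the usual initial value problem.

**Theorem A.** *Let $g(t)$, $t\in[0,T]$, be a complete Ricci flow on $M$. Fix $o\in M$ and write $d_t(x)=d_{g(t)}(o,x)$. Suppose that for some nondecreasing function $b:[0,\infty)\to[1,\infty)$,*

$$|\mathrm{Rm}|(x,t)\le \frac{b(d_t(x))^2}{t},\qquad \operatorname{inj}_{g(t)}(x)\ge\frac{\sqrt t}{b(d_t(x))}\tag{1}$$

*on $M\times(0,T]$, and that*

$$\int_0^\infty\frac{ds}{b(s)}=\infty .\tag{2}$$

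*If $(\hat M,\hat g(t))$ is any complete Ricci flow issued from $(M,g(0))$, then $\hat M=M$, and $\hat g(t)=g(t)$ as long as both are defined.*

One may take, for instance, $b(s)=C(1+s)\log(e+s)$. Even for constant $b$, the theorem removes all curvature hypotheses on the second flow from Lee's theorem, in exchange for noncollapsing of the first.

Topping [To1] showed that a hyperbolic cusp can close up instantly under the flow, whereas noncollapsed surfaces enjoy uniqueness. Condition (2) is the exact threshold between these behaviours.

**Theorem B.** *Let $n\ge2$, and let $b:[0,\infty)\to[1,\infty)$ be nondecreasing with $\int_0^\infty ds/b<\infty$. Then there is a complete $n$-dimensional Ricci flow $(M,g(t))$ of bounded curvature satisfying (1), together with a complete Ricci flow issued from $(M,g(0))$ for which $\hat M\neq M$.*

We do not decide whether (2) is also necessary when competitors are required to live on $M$. In particular, in that narrower class we do not settle strong uniqueness for metrics of bounded curvature that collapse faster than (2) allows.

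We now describe the ingredients of the proofs.

#### The comparison principle

The touching step of our argument is modelled on the comparison principle of Bonsante, Seppi and Smillie [BSS, Theorem 2.1] for spacelike hypersurfaces in Minkowski space. There, only one of the two hypersurfaces has controlled geometry, and their Lorentzian distance is regarded as a function on that one. The distance is bounded a priori, because of a domain of dependence, and it satisfies a differential inequality. It is then touched from above, in the manner of Omori and Yau, by a barrier built from the intrinsic distance of the controlled hypersurface.

These steps have analogues for two Ricci flows. The distance between them is a function $\Theta$ on the spacetime of $g$, formed from the tensors in Kotschwar's energy method [Ko]. Pseudolocality bounds $\Theta$ a priori wherever it was small a little earlier (Lemma 2.2). Under that bound, $\Theta$ satisfies a linear inequality (Lemma 2.3).

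#### The barrier

Suppose that $g$ is regular at scale $r$. The two lemmas show that a discrepancy between the flows advances by a distance of order $r$ in a time of order $r^2$, up to an exponentially small tail. Its speed is thus at most $\Lambda/r$ for a dimensional constant $\Lambda$.

We therefore work in a domain of dependence of the Lorentzian metric $ds^2-\Lambda^2r^{-2}dt^2$, where $s$ stands for the distance from $o$. The barrier decays exponentially with the depth inside this domain. Condition (2) ensures that compact such domains exhaust spacetime. Repeated use of local estimates on a shrinking region also appears in the existence theory of Hochard [Ho] and Simon–Topping [ST].

### Applications

The first consequence concerns the bounded curvature solution of Shi [Sh].

**Corollary C.** *Let $(M,g_0)$ be complete with bounded curvature. Suppose that $\operatorname{inj}(x)\ge1/b(d(o,x))$ for a nondecreasing $b\ge1$ satisfying (2). Then every complete Ricci flow issued from $(M,g_0)$ agrees with the maximal bounded curvature solution as long as both exist.*

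The next two allow unbounded initial curvature.

**Corollary D.** *Let $(M,g_0)$ be complete with $\operatorname{Ric}=\mu g_0$. Suppose that $|\mathrm{Rm}|\le b(d(o,\cdot))^2$ and $\operatorname{inj}\ge1/b(d(o,\cdot))$ for a nondecreasing $b\ge1$ satisfying (2). Then every complete Ricci flow issued from $(M,g_0)$ equals $(1-2\mu t)g_0$ while $2\mu t<1$.*

**Corollary E.** *Let $(M^3,g_0)$ be complete, with Ricci curvature bounded below and with the volumes of unit balls bounded away from zero. Then every complete Ricci flow issued from $(M,g_0)$ agrees with the Simon–Topping solution as long as both exist.*

Lee [Lee] proved short-time uniqueness in the setting of Corollary E when $\operatorname{Ric}\ge0$ and $\hat M=M$.

### Organization of the paper

Section 1 collects the known results that we use. Section 2 proves the comparison principle, and Section 3 deduces Theorem A from it. Section 4 proves the corollaries, and Section 5 proves Theorem B.

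## 1. Preliminaries

We write $B_t(x,\rho)$ for balls of $g(t)$. The norm of $\mathrm{Rm}$ is normalized to dominate the absolute value of every sectional curvature.

### 1.1. Distance along a complete flow

**Lemma 1.1.** *For a complete flow on $M\times[0,T]$, the function $d_{g(t)}(x,y)$ is continuous in $(x,y,t)$, and the sets $\{(x,t):d_t(x)\le L\}$ are compact.*

*Proof.* Let $t_i\to t$. The metrics $g(t_i)$ converge uniformly to $g(t)$ on the compact ball $\overline{B_t(o,L+2)}$. For large $i$, every curve from $o$ of $g(t_i)$-length at most $L+1$ therefore stays in this ball. The ratio of its two lengths tends to one uniformly. Since $L$ is arbitrary, both assertions follow. ∎

The function $t\mapsto d_t(y)$ is locally Lipschitz, and inequalities for its derivative are understood almost everywhere.

**Proposition 1.2** ([Pe, Lemma 8.3(b)]). *At times when $|\mathrm{Rm}|\le\rho^{-2}$ on $B_t(o,\rho)\cup B_t(y,\rho)$, we have $\partial_td_t(y)\ge-4n/\rho$.*

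### 1.2. Curvature estimates

The following two results require no curvature bound on the flow.

**Proposition 1.3** ([Ch, Corollary 2.3]). *A complete Ricci flow on $(0,T]$ has scalar curvature at least $-n/(2t)$.*

**Theorem 1.4** (Perelman [Pe, Theorem 10.1]; in this generality, Huang–Peng [HP2, Corollary 5.1]). *There are $\delta,\varepsilon\in(0,1)$, depending only on $n$, with the following property. Consider a complete Ricci flow on $[0,(\varepsilon\varrho)^2]$. Suppose that at time zero the scalar curvature is at least $-\varrho^{-2}$ on $B(y,\varrho)$, and that every smooth domain $\Omega\subset B(y,\varrho)$ satisfies*

$$\operatorname{Area}(\partial\Omega)^n\ge(1-\delta)\,n^n\omega_n\operatorname{Vol}(\Omega)^{n-1},$$

*where $\omega_n$ is the volume of the Euclidean unit ball. Then $|\mathrm{Rm}|(y,t)\le t^{-1}+(\varepsilon\varrho)^{-2}$ for $0<t\le(\varepsilon\varrho)^2$.*

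We also use two classical estimates.

- *Shi's local estimate* [Sh]. Suppose that $B_{t-\tau\rho^2}(y,\rho)$ is relatively compact and that $|\mathrm{Rm}|\le K\rho^{-2}$ on it during $[t-\tau\rho^2,t]$. Then $|\nabla^k\mathrm{Rm}|(y,t)\le C(n,k,K,\tau)\rho^{-2-k}$.
- *The Cheeger–Gromov–Taylor estimate* [CGT]. In a complete manifold, suppose that $|\mathrm{Rm}|\le K\rho^{-2}$ on $B(x,\rho)$ and $\operatorname{Vol}B(x,\rho)\ge v\rho^n$. Then $\operatorname{inj}(x)\ge c(n,K,v)\rho$.

**Definition 1.5.** A flow is *$\rho$-smooth* at $(x,t)$ if $|\nabla^k\mathrm{Rm}|(x,t)\le\rho^{-2-k}$ for $k=0,1,2$. It is *$\rho$-regular* at $(x,t)$ if moreover its injectivity radius there is at least $\rho$.

### 1.3. The difference of two flows

Let $\hat g$ be issued from $(M,g(0))$. By the flow equation, $\hat g|_M$ extends smoothly to $t=0$. Following [Ko], we define on $M$ the tensors

$$h=\hat g-g,\qquad A=\hat\nabla-\nabla,\qquad S=\widehat{\mathrm{Rm}}-\mathrm{Rm},$$

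with curvature regarded as a $(1,3)$-tensor. We also set

$$S_1=\hat\nabla\widehat{\mathrm{Rm}}-\nabla\mathrm{Rm}=\nabla S+A*\widehat{\mathrm{Rm}} .\tag{3}$$

Here $*$ denotes a linear combination of contractions. Norms, volumes, Laplacians and divergences refer to $g(t)$.

**Lemma 1.6.** *Suppose that on some region $K^{-1}g\le\hat g\le Kg$, and that both curvature tensors and their first covariant derivatives are bounded by $K$. Then on that region there is a tensor $U$ such that, with $C=C(n,K)$,*

$$|\partial_th|\le C|S|,\qquad |\partial_tA|\le C(|h|+|S_1|),$$

$$|\partial_tS-\Delta S-\operatorname{div}U|\le C(|h|+|A|+|S|),\qquad |U|\le C(|h|+|A|).$$

*Proof.* The first inequality holds because the Ricci tensor is a trace of the $(1,3)$-curvature tensor. The second follows by subtracting the two equations $\partial_t\Gamma=g^{-1}*\nabla\operatorname{Ric}$.

For the others, put

$$U^a=\hat g^{ab}\hat\nabla_b\widehat{\mathrm{Rm}}-g^{ab}\nabla_b\widehat{\mathrm{Rm}}=(\hat g^{-1}-g^{-1})*\hat\nabla\widehat{\mathrm{Rm}}+g^{-1}*A*\widehat{\mathrm{Rm}}.$$

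Then $\hat\Delta\widehat{\mathrm{Rm}}=\Delta\widehat{\mathrm{Rm}}+\operatorname{div}U+\hat g^{-1}*A*\hat\nabla\widehat{\mathrm{Rm}}$. It remains to subtract the two equations $\partial_t\mathrm{Rm}=\Delta\mathrm{Rm}+g^{-1}*\mathrm{Rm}*\mathrm{Rm}$. ∎

## 2. The comparison principle

Throughout this section, $g$ is a complete flow on $M\times[0,T]$, and $\hat g$ is a complete flow on $\hat M\times(0,T]$ issued from $(M,g(0))$. Given a positive continuous function $r(t)$, define

$$E(x,t)=r(t)^{-n}\int_{B_t(x,r(t))}\big(|h|^2+r(t)^2|A|^2+r(t)^4|S|^2\big)\,dV,$$

$$\Theta=|h|+r|A|+E^\beta,\qquad\text{where }\beta=\frac1{n+4}.$$

The function $\Theta$ is our distance between the flows. It is invariant under parabolic scaling and vanishes at $t=0$. It is continuous, by Lemma 1.1 and because metric spheres have measure zero.

**Theorem 2.1.** *There are constants $\Lambda,C_0\ge1$, depending only on $n$, with the following property. Let $r:[0,T]\to(0,\infty)$ be Lipschitz and nondecreasing with $(r^2)'\le1$. Let $s:[0,T]\to[0,\infty)$ satisfy $s'=-\Lambda/r$. Put*

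$$\mathcal C=\{(x,t):d_t(x)\le s(t)\},\qquad \mathcal C^+=\{(x,t):d_t(x)\le s(t)+100r(t)\}.$$

*Assume that:*

1. *$g$ is $r(t)$-regular at every $(x,t)\in\mathcal C^+$;*
2. *for some $t_*>0$, the flow $\hat g$ is $r(t)$-smooth at every $(x,t)\in\mathcal C^+$ with $t\le t_*$, and $2r(t)^2\le t$ whenever $t\ge t_*$.*

*Then on $\mathcal C$,*

$$\Theta\le C_0e^{-\varphi},\qquad\text{where }\ \varphi(x,t)=\frac{s(t)-d_t(x)}{r(t)} .$$

The second hypothesis constrains $\hat g$ only on a compact set and for an arbitrarily short time. In Section 3 it will follow from smoothness alone.

The proof rests on two local lemmas, which involve dimensional constants $c_0,\varepsilon_0\in(0,1/4]$ to be fixed in the first of them. Choose a point $(x_0,t_0)$ with $t_0>0$ and a number $\theta\in(0,c_0]$. Set

$$r_0=r(t_0),\qquad B_k=B_{t_0}(x_0,kr_0),$$

$$I=[\max(0,t_0-3c_0r_0^2),\,t_0],\qquad t_1=\max(0,t_0-\theta r_0^2).$$

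Both lemmas assume the following.

- **(a)** The flow $g$ is $(r_0/2)$-regular on $B_{10}\times I$, and $r_0/2\le r(t)\le r_0$ on $I$.
- **(b)** Either $t_0\ge2r_0^2$, or $\hat g$ is $(r_0/2)$-smooth on $B_{10}\times I$.
- **(c)** We have $\Theta\le\varepsilon_0$ on $B_{10}\times(I\cap[0,t_1])$.

In their proofs we rescale so that $r_0=1$. Constants denoted by $C$ depend only on $n$; in particular, they do not depend on $\theta$.

The first lemma is the a priori bound.

**Lemma 2.2.** *One can choose $c_0$ and $\varepsilon_0$, depending only on $n$, so that (a)–(c) imply the following. On $B_8\times[t_1,t_0]$,*

$$C^{-1}g\le\hat g\le Cg,\qquad r_0|A|\le C,\qquad r_0^{2+k}|\hat\nabla^k\widehat{\mathrm{Rm}}|\le C\quad(k=0,1,2).\tag{4}$$

*Moreover, $\Theta\le C$ on $B_5\times[t_1,t_0]$.*

*Proof.* Let $\delta$ and $\varepsilon$ be as in Theorem 1.4. We will choose a dimensional constant $\varrho\le1/10$ with $\varrho^{-2}\ge n/2$, and set $3c_0=(\varepsilon\varrho)^2$. By (a), if $\varrho$ is small, then $g(t)$-lengths of curves in $B_{10}$ change by a factor of at most $1.1$ during $I$.

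We first bound the curvature of $\hat g$ and its derivatives. There is nothing to prove under the second alternative of (b). So suppose that $t_0\ge2$, and let $t_2=t_0-3c_0\ge1$. By Proposition 1.3, the scalar curvature of $\hat g(t_2)$ is at least $-n/2\ge-\varrho^{-2}$.

Let $y\in B_9$. By (a), the ball $B_{t_2}(y,2\varrho)$ is a normal coordinate ball for $g(t_2)$, on which $g(t_2)$ differs from the Euclidean metric by at most $C\varrho^2$. By (c), we have $|h|\le\varepsilon_0$ there. Hence this ball contains the ball of radius $\varrho$ about $y$ in $(\hat M,\hat g(t_2))$. For $\varrho$ and $\varepsilon_0$ small enough, the latter ball satisfies the isoperimetric hypothesis of Theorem 1.4. We now fix these constants.

Applying Theorem 1.4 to $\hat g$ on $[t_2,t_0]$ gives

$$|\widehat{\mathrm{Rm}}|_{\hat g}\le 2/c_0\qquad\text{on }B_9\times[t_0-2c_0,t_0].$$

Hypothesis (c) also applies at time $t_0-2c_0$. At that time, therefore, the $\hat g$-ball of radius $1/2$ about any point of $B_8$ is relatively compact in $B_9$. Shi's estimate now bounds the first two derivatives of $\widehat{\mathrm{Rm}}$, in the norm of $\hat g$, on $B_8\times[t_0-c_0,t_0]$. This set contains $B_8\times[t_1,t_0]$.

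At time $t_1$ we have $|h|\le\varepsilon_0$ and $|A|\le2\varepsilon_0$. During $[t_1,t_0]$, both Ricci tensors and their first derivatives are bounded on $B_8$. Integrating the evolution equations of the metrics and of their connections gives (4).

Finally, the balls defining $E$ on $B_5\times[t_1,t_0]$ lie in $B_8$ and have bounded volume. Thus (4) bounds $\Theta$. ∎

The second lemma plays the role of the differential inequality.

**Lemma 2.3.** *Under (a)–(c),*

$$\Theta(x_0,t_0)\le C\sup_{B_5}\Theta(\cdot,t_1)+C\theta^\beta\sup_{B_5\times[t_1,t_0)}\Theta .\tag{5}$$

*Proof.* By (4), Lemma 1.6 applies on $B_8\times[t_1,t_0]$ with a dimensional constant. We treat the integral and pointwise parts of $\Theta$ separately.

*The integral part.* Put $e=|h|^2+|A|^2+|S|^2$. Let $\psi$ be a time-independent Lipschitz function that equals one on $B_1$, vanishes outside $B_2$, and satisfies $0\le\psi\le1$ and $|\nabla\psi|\le2$. Lemma 1.6 and (3) give

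$$\partial_te\le2\langle\Delta S+\operatorname{div}U,S\rangle+C|A||\nabla S|+Ce .$$

Multiply by $\psi^2$ and integrate by parts. The term $-2\int\psi^2|\nabla S|^2$ absorbs all other occurrences of $\nabla S$ by Young's inequality. Since the scalar curvature of $g$ is bounded, we obtain

$$\frac d{dt}\int\psi^2e\,dV\le C\int(\psi^2+|\nabla\psi|^2)\,e\,dV\le C\int_{B_2}e\,dV .$$

By (a) and volume comparison, $B_2$ is covered by a bounded number of balls $B_t(y,r(t))$ with $y\in B_2$. Thus $\int_{B_2}e\,dV\le C\sup_{B_2}E(\cdot,t)$, and integration in time yields

$$E(x_0,t_0)\le C\sup_{B_2}E(\cdot,t_1)+C\theta\sup_{B_2\times[t_1,t_0)}E .$$

Taking the power $\beta$ bounds $E(x_0,t_0)^\beta$ by the right-hand side of (5).

*The pointwise part.* Fix $t\in[t_1,t_0]$ and put $m=E(x_0,t)$. We claim that

$$|S|(x_0,t)+|S_1|(x_0,t)\le Cm^\beta .\tag{6}$$

The identities

$$\nabla S=S_1-A*\widehat{\mathrm{Rm}},\qquad \nabla S_1=\hat\nabla^2\widehat{\mathrm{Rm}}-\nabla^2\mathrm{Rm}+A*\hat\nabla\widehat{\mathrm{Rm}},$$

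together with (4), show that $S$, $S_1$, $\nabla S$ and $\nabla S_1$ are bounded.

For $0<\lambda\le1/4$, choose a smooth function $\zeta\ge0$ of integral one, supported in $B_t(x_0,\lambda)$, with

$$\|\zeta\|_{L^2}\le C\lambda^{-n/2},\qquad\|\nabla\zeta\|_{L^2}\le C\lambda^{-n/2-1}.$$

Averaging $|S|$ against $\zeta$ gives $|S|(x_0,t)\le C\lambda+C\lambda^{-n/2}m^{1/2}$.

For $S_1$, choose a unit tensor $V$ at $x_0$ with $\langle S_1,V\rangle=|S_1|$. Extend it by parallel transport along radial geodesics, so that $|\nabla V|\le C$ by (a). Using (3) and integrating the term $\nabla S$ by parts, we find

$$|S_1|(x_0,t)\le C\lambda+\Big|\int\langle S_1,\zeta V\rangle\,dV\Big|\le C\lambda+C\lambda^{-n/2-1}m^{1/2}.$$

If $0<m^\beta\le1/4$, the choice $\lambda=m^\beta$ proves (6). If $m=0$, let $\lambda\to0$. If $m^\beta>1/4$, then (6) follows from the boundedness of $S$ and $S_1$.

Lemma 1.6 and (6) now show that $|h|+|A|$ grows along $\{x_0\}\times[t_1,t_0]$ at a rate of at most $C\Theta(x_0,t)$. Hence

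$$(|h|+|A|)(x_0,t_0)\le C\Theta(x_0,t_1)+C\theta\sup_{t\in[t_1,t_0)}\Theta(x_0,t).$$

Since $\theta\le\theta^\beta$, this completes the proof. ∎

*Proof of Theorem 2.1.* Let $C_0\ge1$ be at least as large as the bound for $\Theta$ in Lemma 2.2 and the constant in (5). First choose $\theta\in(0,c_0]$ so that

$$C_0e^{20}\theta^\beta\le\tfrac14 .$$

Then choose $\Lambda$ so large that $N=(\Lambda-4n)\theta$ satisfies

$$N\ge20,\qquad C_0e^{20-N}\le\varepsilon_0\le\tfrac14 .$$

Our barrier is $\Psi=C_0e^{-\varphi}$, defined on all of $M\times[0,T]$.

Suppose that $\Theta\ge\Psi$ somewhere in $\mathcal C$. This set is compact by Lemma 1.1, so there is such a point $(x_0,t_0)$ with $t_0$ minimal. We have $t_0>0$, since $\Theta(\cdot,0)=0$. Write $\varphi_0\ge0$ and $\Psi_0\le C_0$ for the values of $\varphi$ and $\Psi$ at this point. We will verify (a)–(c), and then contradict $\Theta(x_0,t_0)\ge\Psi_0$.

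Since $(r^2)'\le1$ and $3c_0\le3/4$, we have $r_0/2\le r(t)\le r_0$ on $I$. For $y\in B_{10}$, put $u(t)=s(t)-d_t(y)$. Then $u(t_0)\ge(\varphi_0-10)r_0$.

At any time $t\in I$ with $u(t)>-40r_0$, the balls $B_t(y,r(t))$ and $B_t(o,r(t))$ lie in $\mathcal C^+$. Proposition 1.2 then gives

$$u'\le-\frac{\Lambda-4n}{r(t)}\le-\frac{\Lambda-4n}{r_0}.$$

So $u$ increases as we move backward from $t_0$, and the condition $u>-40r_0$ persists throughout $I$. Therefore

$$\frac{u(t)}{r_0}\ge\varphi_0-10+(\Lambda-4n)\frac{t_0-t}{r_0^2}\ge-10 .$$

In particular $B_{10}\times I\subset\mathcal C^+$, so the two hypotheses of the theorem give (a) and (b). Since $1\le r_0/r(t)\le2$, we also obtain

$$\varphi(y,t)\ge\varphi_0-20+(\Lambda-4n)\frac{t_0-t}{r_0^2}\qquad\text{on }B_{10}\times I.\tag{7}$$

Next we claim that

$$\Theta\le e^{20-N}\Psi_0\qquad\text{on }B_{10}\times(I\cap[0,t_1]).\tag{8}$$

If $t_1=0$, the left-hand side vanishes. Otherwise, (7) gives $\varphi\ge\varphi_0-20+N\ge0$ on this set. The set thus lies in $\mathcal C$, and (8) follows from the minimality of $t_0$. Since $e^{20-N}\Psi_0\le\varepsilon_0$, hypothesis (c) holds as well.

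Now consider a point of $B_5\times[t_1,t_0)$. If it lies in $\mathcal C$, then $\Theta\le\Psi$ there by minimality. If it does not, then $\varphi<0$, and the a priori bound gives $\Theta\le C_0\le\Psi$. In both cases, (7) yields $\Theta\le e^{20}\Psi_0$.

Substituting this estimate and (8) in (5), we get

$$\Theta(x_0,t_0)\le\big(C_0e^{20-N}+C_0e^{20}\theta^\beta\big)\Psi_0\le\tfrac12\Psi_0 ,$$

which is the desired contradiction. ∎

**Remark 2.4.** Pseudolocality was applied to $\hat g$ only on compact intervals of positive times. If $\hat g$ has bounded curvature on each such interval, with no restriction on the rate as $t\to0$, the earlier version of Theorem 1.4 due to Chau, Tam and Yu [CTY] suffices.

## 3. Uniqueness

In this section we prove Theorem A by exhausting spacetime with regions to which Theorem 2.1 applies. Restrict both flows to a common time interval and rescale it to $[0,1]$. This replaces $b(s)$ by $b(cs)$ for some $c>0$, which preserves (2).

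**Lemma 3.1.** *There is $\lambda_0=\lambda_0(n)>0$ such that, for $t>0$, the flow $g$ is $\lambda_0\rho$-regular at $(x,t)$, where*

$$\rho=\frac{\sqrt t}{b(d_t(x)+1)} .$$

*Proof.* The injectivity radius bound is part of (1). Note that $\rho\le\sqrt t\le1$, and let $J=[t-\rho^2/(128n),\,t]$. For $t'\in J$ we have $t'\ge t/2$. So (1) gives $|\mathrm{Rm}|\le2\rho^{-2}$ at time $t'$ wherever $d_{t'}\le d_t(x)+1$.

Let $y\in B_t(x,\rho/2)$. As long as $d_{t'}(y)\le d_t(x)+3/4$, Proposition 1.2 with radius $\rho/4$ gives $\partial_{t'}d_{t'}(y)\ge-16n/\rho$. Moving backward across $J$, the distance $d_{t'}(y)$ thus increases by at most $1/8$, and the condition persists.

It follows that $|\mathrm{Rm}|\le2\rho^{-2}$ on $B_t(x,\rho/2)\times J$. The metrics on this set are uniformly equivalent, and Shi's estimate gives the derivative bounds. ∎

*Proof of Theorem A.* Define

$$\sigma(s)=\int_{s+2}^{s+3}\frac{du}{b(u)} .$$

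This function is positive, nonincreasing and $1$-Lipschitz. It satisfies $\sigma(s)\le1/b(s+2)\le1$, and $\int_0^\infty\sigma=\infty$ by (2). Set

$$\lambda=\min\Big(\lambda_0,\ \frac1{100},\ \frac1{4\Lambda}\Big).$$

Fix $L>0$. Because $\int_0^\infty\sigma$ diverges, there is a finite $L'$ with $\int_L^{L'}\sigma=2\Lambda/\lambda$. The set $\mathcal K=\{d_t(x)\le L'+1\}$ is compact in $M\times[0,1]$, and both flows are smooth. Hence there is $r_*>0$ such that $g$ is $r_*$-regular and $\hat g$ is $r_*$-smooth on $\mathcal K$.

Choose $t_*\in(0,1]$ with $\lambda\sqrt{t_*}\le r_*$. Define $s(t)$ and $r(t)$ by

$$\int_L^{s(t)}\sigma=\frac\Lambda\lambda\int_t^1\frac{dt'}{\sqrt{\max(t',t_*)}},\qquad r(t)=\lambda\sqrt{\max(t,t_*)}\;\sigma(s(t)).$$

Then $s'=-\Lambda/r$ and $L\le s(t)\le L'$. The important point is that $L'$ was chosen before $t_*$. The function $r$ is Lipschitz, nondecreasing and at most $1/100$, and

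$$(r^2)'\le\lambda^2+2r\lambda|s'|=\lambda^2+2\lambda\Lambda\le1 .$$

On $\mathcal C^+$ we have $d_t(x)\le s(t)+1$, so $\mathcal C^+\subset\mathcal K$. For $t\le t_*$ we have $r(t)\le r_*$, which gives the required bounds on both flows. For $t\ge t_*$ we have $2r(t)^2\le t$. Moreover, on $\mathcal C^+$ at such times,

$$r(t)\le\frac{\lambda_0\sqrt t}{b(s(t)+2)}\le\frac{\lambda_0\sqrt t}{b(d_t(x)+1)},$$

so $g$ is $r(t)$-regular there by Lemma 3.1.

Theorem 2.1 therefore applies. Since $s(t)\ge L$ and $r(t)\le1$, it gives

$$|\hat g-g|(x,t)\le C_0\,e^{-(L-d_t(x))}\qquad\text{whenever }d_t(x)\le L .$$

Letting $L\to\infty$, we conclude that $\hat g=g$ on $M\times(0,1]$.

Finally, $(M,g(t))$ is a complete open submanifold of $(\hat M,\hat g(t))$, so it is also closed. As $\hat M$ is connected, $\hat M=M$. ∎

## 4. Applications

We begin with a simple observation, which is also needed in Section 5.

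**Lemma 4.1.** *Let $g(t)$, $t\in[0,T]$, be a complete Ricci flow of bounded curvature. There is $c>0$ such that*

$$\operatorname{inj}_{g(t)}(x)\ge c\min\big(1,\operatorname{inj}_{g(0)}(x)\big)\qquad\text{on }M\times[0,T].$$

*Proof.* Put $\iota=\min(1,\operatorname{inj}_{g(0)}(x))$. By the curvature bound, $B_0(x,\iota)$ has $g(0)$-volume at least $c_1\iota^n$. The metrics $g(t)$ are uniformly equivalent, so there are uniform constants $K$ and $c_2$ such that $B_t(x,K\iota)$ has $g(t)$-volume at least $c_2\iota^n$. The Cheeger–Gromov–Taylor estimate concludes the proof. ∎

*Proof of Corollary C.* Restrict the bounded curvature solution to a compact interval $[0,T]$. Then $d_0\le Kd_t$ for some $K$. By Lemma 4.1, the solution satisfies (1) with $b(s)$ replaced by $Cb(Ks)$, for $C$ large. This function still satisfies (2), and Theorem A applies. ∎

*Proof of Corollary D.* On any interval $[0,T]$ with $2\mu T<1$, the factor $1-2\mu t$ is bounded above and away from zero. So the flow $(1-2\mu t)g_0$ satisfies (1) with a function of the form $Cb(Ks)$, and Theorem A applies. ∎

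*Proof of Corollary E.* Simon and Topping [ST] construct a complete flow from $g_0$ for which

$$|\mathrm{Rm}|\le\alpha/t,\qquad\operatorname{Ric}\ge-\alpha,\qquad\operatorname{Vol}B_t(x,1)\ge v,$$

with positive constants $\alpha$ and $v$. On a compact time interval, Bishop–Gromov comparison gives $\operatorname{Vol}B_t(x,\sqrt t)\ge c\,t^{3/2}$. The Cheeger–Gromov–Taylor estimate then gives $\operatorname{inj}_{g(t)}\ge c'\sqrt t$. Thus (1) holds with $b$ constant. ∎

The last argument works in every dimension, for any complete flow satisfying the three displayed bounds.

## 5. Optimality

We prove Theorem B by adapting Topping's contracting cusps [To1] to a cusp of prescribed width. The tool is a smoothing estimate for the equation $\partial_tv=\Delta\log v$, which is the Ricci flow of the metrics $v|dz|^2$.

**Theorem 5.1** (Topping–Yin [TY]). *Let $v$ be a smooth positive solution of $\partial_tv=\Delta\log v$ on $\mathbb D\times[0,T)$, where $\mathbb D$ is the unit disc. Let $H|dz|^2$ be the complete hyperbolic metric of $\mathbb D$, and let $\alpha\ge0$. There is a universal constant $C$ such that*

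$$v(t)\le C(\alpha+t)H\qquad\text{whenever }\ 2\pi t\ge\big\|(v(0)-\alpha H)_+\big\|_{L^1(\mathbb D)} .$$

*Proof of Theorem B.* It suffices to treat $n=2$, since taking the product with $\mathbb R^{n-2}$ preserves (1).

*The flow that keeps its cusp.* Set

$$f(s)=\int_0^\infty\frac{du}{b(u/2)\cosh(s-u)} .$$

This function is smooth, positive and integrable, and it satisfies $|f'|,|f''|\le f$. In particular, $f(s)\to0$ as $s\to\infty$. Restricting the integral to $[s-1,s]$ shows that $f(s)\ge c/b(s/2)$ for $s\ge1$.

Let $g_0$ be a smooth rotationally symmetric metric on $M=\mathbb R^2$ that equals $ds^2+f(s)^2d\vartheta^2$ for $s\ge1$, where $s$ is the distance from the origin $o$. It is complete and has finite area. Its curvature, which is $-f''/f$ for $s\ge1$, is bounded. For large $s$, a ball of radius $f(s)$ at distance $s$ from $o$ has area comparable to $f(s)^2$. Hence the Cheeger–Gromov–Taylor estimate gives

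$$\operatorname{inj}_{g_0}\ge c/b(s/2)\qquad\text{on }M.$$

Let $g(t)$ be the bounded curvature solution from $g_0$, on an interval so short that $d_0\le2d_t$. By Lemma 4.1, we have $\operatorname{inj}_{g(t)}\ge c'/b(d_t)$. Shorten the interval so that $\sqrt T\le c'$ and $T\sup|\mathrm{Rm}|\le1$. Then (1) holds.

*The flow that closes the cusp.* Since $\int^\infty ds/f=\infty$, the surface $(M,g_0)$ is conformal to $S^2\setminus\{p\}$. Write $g_0=w\,g_{S^2}$, where $w\in L^1(S^2)$ because the area is finite.

In the coordinate $\xi=\int ds/f$, the function $w$ is comparable to $f^2e^{2\xi}$ near $p$. The logarithmic derivative of $f^2e^{2\xi}$ with respect to $s$ is at least $2/f-2$. So $w\to\infty$ at $p$.

Truncating $w$ smoothly at increasing heights gives smooth positive functions $w_1\le w_2\le\dots\le w$ on $S^2$. They can be chosen to agree with $w$ outside discs that shrink to $p$.

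The Ricci flow from $w_jg_{S^2}$ exists up to time $\operatorname{Area}(w_jg_{S^2})/8\pi$, by [Ha, Cho]. These flows are thus defined on a common interval $[0,T']$. By the maximum principle their conformal factors increase with $j$, and so they have a common positive lower bound.

For upper bounds, apply Theorem 5.1 in coordinate discs. Given $\tau>0$, the integrability of $w$ lets us choose $\alpha$, independently of $j$, so that the $L^1$ norm in that theorem is at most $2\pi\tau$. This bounds the conformal factors on $S^2\times[\tau,T']$. In a disc whose closure avoids $p$, we can choose $\alpha$ so that the norm vanishes. There the bound holds locally up to $t=0$.

The equations are therefore uniformly parabolic on these sets. By interior parabolic regularity, the flows converge smoothly on $S^2\times(0,T']$, and locally smoothly on $M\times[0,T']$. The limit is a complete Ricci flow on $\hat M=S^2\ne M$ issued from $(M,g_0)$. ∎
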